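\documentclass[final,leqno]{siamltex}
\usepackage{amssymb,amsmath}
\newcommand{\Sd}{\mathbb{S}^d}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}

\title{Regularized least-squares construction of spherical designs of optimal size in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the construction of spherical $t$-designs on $\Sd$ with the optimal number $N=O(t^d)$ of points. Such designs exist by a theorem of Bondarenko, Radchenko and Viazovska, whose topological proof gives no efficient way of finding them. We first show that an iteration built on a regularized least-squares operator is a contraction in the uniform norm, and that it carries every sufficiently uniform point set to an exact design. Then we choose its parameters so that any prescribed point of a well-separated design of optimal size is computed to accuracy $\varepsilon$, deterministically, in time polynomial in $\log(N/\varepsilon)$. The whole design is thus computed in nearly linear time. Finally, we obtain nested designs of optimal size, and smooth design curves of optimal length in every dimension $d\ge3$.
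\end{abstract}

\pagestyle{myheadings}
\thispagestyle{plain}
\markboth{CONSTRUCTION OF SPHERICAL DESIGNS}{CONSTRUCTION OF SPHERICAL DESIGNS}

\section{Introduction}

Equal-weight cubature rules on the unit sphere $\Sd\subset\RR^{d+1}$ have been studied for several decades in approximation theory and combinatorics (see the survey \cite{AZ}). One of their uses is the recovery of a function from noisy values: the least-squares scheme of \cite{ACSW}, for example, takes the points of such a rule as its nodes.

Let $\sigma$ be the normalized area measure on $\Sd$, and let $\PP_t$ be the space of spherical polynomials of degree at most $t$. A list of points $x_1,\dots,x_N\in\Sd$ is a \emph{spherical $t$-design} if
\begin{equation}\label{design}
\frac1N\sum_{i=1}^Np(x_i)=\int_{\Sd}p\,d\sigma\qquad\text{for all }p\in\PP_t .
\end{equation}
Necessarily $N\ge c_dt^d$ \cite{DGS}. Korevaar and Meyers \cite{KM} conjectured that $O(t^d)$ points suffice. Bondarenko, Radchenko and Viazovska proved this in \cite{BRV1}, and showed in \cite{BRV2} that the points can be taken well separated.

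Our problem is to find these designs efficiently. The proofs in \cite{BRV1,BRV2} rest on topological degree theory, and general algorithms for real polynomial systems such as (\ref{design}) have running time bounds exponential in $N$. Product constructions \cite{KM} and closed formulas \cite{X} need more points by an unbounded factor. Numerical optimization produces convincing candidates of high degree \cite{GP,W}, and on $\mathbb S^2$ existence with $(t+1)^2$ points has been verified by interval arithmetic for $t\le100$ \cite{CFL}. These computations, however, treat one degree at a time and carry no guarantee for the next. To the best of our knowledge, no algorithm has been proved to construct designs with $O(t^d)$ points in time polynomial in $t$, even for $d=2$.

We solve this problem in a strong form. For every $N$ we specify a well-separated configuration which is a $t$-design whenever $N\ge C_dt^d$. Its $i$th point can be computed to accuracy $\varepsilon$, without computing the whole design, in
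\[
O\bigl((\log(2N/\varepsilon))^{C_d}\bigr)
\]
bit operations (Theorem \ref{th:main}). The argument does not use \cite{BRV1,BRV2}, and so it also gives a proof of their theorems by the contraction principle.

Our starting point is the analysis of Pereverzyev, Sloan and Tkachenko \cite{PST}. On the nodes of an exact positive cubature rule, a rotationally invariant penalty turns least-squares fitting into an explicit spectral filter. The effect of bounded data errors is then measured by the uniform operator norm of the filter, and this norm is governed by the penalization weights. We apply the idea to a different kind of error, namely the displacement that separates $N$ equal point masses from the measure $\sigma$. We choose weights for which the fit reproduces low degrees exactly, has bounded norm, and is local. The fitted displacement is subtracted from the points, and the step is repeated.

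Other ingredients also have precedents. Starting from an equal-area partition and testing displacements against gradients of polynomials is the strategy of \cite{BRV1}. Our partition is a variant of the one in \cite{L}, and our kernel is localized by a fast decreasing polynomial in the sense of \cite{IT}. The new element is the fixed point equation (\ref{T}), which contracts in the uniform norm with no loss in the degree.

We do not optimize the constants. In particular, the conjecture of Hardin and Sloane \cite{HS} that $(1/2+o(1))t^2$ points suffice on $\mathbb S^2$ is not addressed, and we make no claim about practical running times.

The plan is as follows. Section 2 introduces the kernel. In Section 3 we define the correction step and show that its fixed points are designs. Section 4 contains the error bounds that imply convergence. In Section 5 we choose the parameters and estimate the cost. The last section gives further applications.

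\section{Preliminaries}

Throughout, $d\ge2$ is fixed. The letters $c$ and $C$ denote positive constants that depend only on $d$ and may change from line to line, and $a\asymp b$ means $ca\le b\le Ca$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the supremum norm on $\Sd$. The projection onto the tangent space at $y$ is $\Pi_y=I-yy^T$. The surface gradient $\nabla p$ is regarded as a function with values in $\RR^{d+1}$. If $p\in\PP_t$, its components belong to $\PP_{t+1}$.

On a great circle, a scalar or vector polynomial $q$ of degree at most $m$ is a trigonometric polynomial of degree at most $m$. Bernstein's inequalities therefore give
\begin{equation}\label{bern}
|q(x)-q(y)|\le 2m|x-y|\,\|q\|,\qquad x,y\in\Sd,
\end{equation}
and
\begin{equation}\label{growth}
|q(w)|\le Ce^{m|\operatorname{Im}w|}\|q\|,\qquad w\in\mathbb C^{d+1},\quad \textstyle\sum_kw_k^2=1 .
\end{equation}
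For (\ref{growth}), write $w=a\cosh r+ib\sinh r$ with $a,b$ real and orthonormal and $r\ge0$.

Let $Z_k(x\cdot y)$ be the reproducing kernel of the spherical harmonics of degree $k$ in $L^2(\sigma)$, and let $G_k=Z_k/Z_k(1)$. Convex combinations of the $G_k$ are bounded by $1$ on $[-1,1]$ and are closed under multiplication \cite{Sch}. The reproducing kernel of $\PP_m$ is $\sum_{k\le m}Z_k=D_m\kappa_m$, where $D_m=\dim\PP_m\asymp(m+1)^d$ and
\begin{equation}\label{hyp}
\kappa_m(u)=\frac{P_m^{(d/2,d/2-1)}(u)}{P_m^{(d/2,d/2-1)}(1)}
={}_2F_1\Bigl(-m,m+d;\frac d2+1;\frac{1-u}2\Bigr).
\end{equation}
Thus $\kappa_m$ is a convex combination of the $G_k$. By Markov's inequality and the estimates for Jacobi polynomials in \cite[Theorem 7.32.2]{Sz}, there is $A=A(d)\ge1$ such that, for $m\ge1$,
\begin{equation}\label{kappa}
|\kappa_m|\le1,\qquad|\kappa_m'|\le m^2,\qquad
|\kappa_m(\cos\theta)|\le\frac{A}{m\theta}\quad(0<\theta\le\pi).
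\end{equation}

For an integer $n\ge1$ we put $m_j=\lfloor4^{-j}n\rfloor$ and define
\begin{equation}\label{Phi}
W=\prod_{j\ge0,\ 4^j\le n}\kappa_{m_j}^{\,2^j},\qquad\Phi=D_{3n}\,\kappa_{3n}\,W .
\end{equation}
Then $\deg W\le2n$ and $\deg\Phi\le5n$. Only $O(\log 2n)$ different factors occur, which will make $\Phi$ cheap to evaluate.

\begin{lemma}\label{le:kernel}
We have $\Phi=\sum_{k=0}^{5n}h_kZ_k$, where $0\le h_k\le1$, and $h_k=1$ for $k\le n$. In particular,
\begin{equation}\label{repro}
\int_{\Sd}\Phi(z\cdot y)q(z)\,d\sigma(z)=q(y),\qquad q\in\PP_n .
\end{equation}
Moreover, there is $c_0=c_0(d)>0$ such that, with $\omega(z,y)=n^d\exp(-c_0\sqrt{n|z-y|})$,
\begin{equation}\label{decay}
|\Phi(z\cdot y)|\le C\omega(z,y),\qquad|\nabla_y\Phi(z\cdot y)|\le Cn\,\omega(z,y).
\end{equation}
\end{lemma}

\begin{proof}
The product $WG_k$ is a convex combination $\sum_{\ell\le2n+k}b_\ell G_\ell$. Hence
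\[
h_k=\int_{\Sd}\Phi(z\cdot y)G_k(z\cdot y)\,d\sigma(y)=\sum_{\ell\le3n}b_\ell ,
\]
which proves the statements about $h_k$.

Let $z\cdot y=\cos\theta$. Suppose that $n\theta\ge4A$, and take the largest $j$ with $4^j\le n\theta/(4A)$. Then $4^j\le n$ and $m_j\theta\ge2A$, so $|\kappa_{m_j}(\cos\theta)|\le1/2$. The squares of the degrees of all factors in (\ref{Phi}), counted with multiplicity, sum to at most $11n^2$. By (\ref{kappa}) and the product rule,
\[
|\Phi(\cos\theta)|\le D_{3n}2^{-2^j},\qquad|\Phi'(\cos\theta)|\le11n^2D_{3n}2^{1-2^j},
\]
where $2^j\ge c\sqrt{n\theta}$. If $n\theta<4A$, the same bounds hold without the powers of $2$. Since $|\nabla_y\Phi(z\cdot y)|=|\Phi'(\cos\theta)|\sin\theta$, we obtain (\ref{decay}) for sufficiently small $c_0$.
\end{proof}

Two immediate properties of the majorant $\omega$ will be used repeatedly:
\begin{equation}\label{omega}
\int_{\Sd}\omega(z,y)\,d\sigma(y)\le C,\qquad
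\omega(z,y')\le C\omega(z,y)\quad\text{if }|y-y'|\le C/n .
\end{equation}

\section{Regularized least-squares correction and its fixed points}

Let $(y_\nu,w_\nu)$ be a positive cubature rule for $\sigma$ that is exact on $\PP_{2M}$, and let $R_M$ multiply the harmonics of degree $k$ by $\beta_k$. By discrete orthogonality, the minimizer over $p\in\PP_M$ of
\[
\sum_\nu w_\nu\bigl(p(y_\nu)-f(y_\nu)\bigr)^2+\alpha\sum_\nu w_\nu\bigl(R_Mp(y_\nu)\bigr)^2
\]
is
\begin{equation}\label{ls}
z\mapsto\sum_\nu w_\nu f(y_\nu)\sum_{k=0}^M\frac{Z_k(z\cdot y_\nu)}{1+\alpha\beta_k^2}.
\end{equation}
This is \cite[Theorem 3.1]{PST}, and the proof given there for $d=2$ applies to every $d$. We take
\begin{equation}\label{beta}
M=5n,\qquad\alpha\beta_k^2=h_k^{-1}-1\in[0,\infty],
\end{equation}
where an infinite weight excludes the corresponding degree. The inner sum in (\ref{ls}) is then $\Phi(z\cdot y_\nu)$. For polynomial data and a sufficiently exact rule, the fit equals $\int\Phi(z\cdot y)f(y)\,d\sigma(y)$, and it is convenient to work with this integral form. By (\ref{decay}) and (\ref{omega}), its uniform norm is bounded independently of $n$. Without the penalty, the norm would grow like a power of $n$.

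We next describe the initial data. A \emph{$\rho$-allocation} for points $a_1,\dots,a_N\in\Sd$ is a decomposition $\sigma=\sigma_1+\dots+\sigma_N$ into positive measures such that
\[
\sigma_i(\Sd)=\frac1N,\qquad|y-a_i|\le\rho\quad\text{on the support of }\sigma_i .
\]
An equal-area partition with a point in each cell is the basic example. We also allow a set $I$ of indices whose points are not to be moved. This set will be empty except in Theorem \ref{th:nested}.

The unknown is a vector field $v$ in the space $\mathcal V=(\PP_{5n})^{d+1}$, with the norm $\|\cdot\|$. It determines the points
\begin{equation}\label{points}
x_i(v)=\frac{b_i(v)}{|b_i(v)|},\qquad
b_i(v)=\begin{cases}a_i+\Pi_{a_i}v(a_i),&i\notin I,\\ a_i,&i\in I.\end{cases}
\end{equation}
For $y\in\Sd$ and $b\in\RR^{d+1}$ with $|b-y|\le1/2$, let
\begin{equation}\label{J}
\gamma(s)=\frac{(1-s)y+sb}{|(1-s)y+sb|},\qquad
J(y,b;z)=\int_0^1\Phi\bigl(z\cdot\gamma(s)\bigr)\gamma'(s)\,ds .
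\end{equation}
So $J$ is the filtered displacement from $y$ to $b/|b|$. The correction step is
\begin{equation}\label{T}
Tv(z)=\sum_{i=1}^N\int_{\Sd}\Bigl[\Phi(z\cdot y)\,\Pi_yv(y)-J\bigl(y,b_i(v);z\bigr)\Bigr]d\sigma_i(y).
\end{equation}
It is defined whenever $\rho+\|v\|\le1/2$, and $Tv\in\mathcal V$. The first term is the least-squares fit to the tangential part of $v$. The second is the filtered displacement from $\sigma$ to the current points.

\begin{theorem}\label{th:fixed}
If $Tv=v$, then $x_1(v),\dots,x_N(v)$ is a spherical $(n-1)$-design.
\end{theorem}

\begin{proof}
Let $p\in\PP_{n-1}$. The components of $\nabla p$ lie in $\PP_n$, so (\ref{repro}) gives
\[
\int_{\Sd}J(y,b;z)\cdot\nabla p(z)\,d\sigma(z)=\int_0^1\gamma'(s)\cdot\nabla p(\gamma(s))\,ds=p(b/|b|)-p(y).
\]
We apply (\ref{repro}) to the first term of (\ref{T}) as well, and note that $\Pi_yv(y)\cdot\nabla p(y)=v(y)\cdot\nabla p(y)$. This yields
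\[
\int_{\Sd}Tv\cdot\nabla p\,d\sigma=\int_{\Sd}v\cdot\nabla p\,d\sigma-\Bigl(\frac1N\sum_{i=1}^Np(x_i(v))-\int_{\Sd}p\,d\sigma\Bigr).
\]
If $Tv=v$, the expression in parentheses vanishes.
\end{proof}

\section{Error bounds}

The two terms in (\ref{T}) have almost the same derivative with respect to $v$. The following lemma quantifies this.

\begin{lemma}\label{le:J}
Let $|b-y|\le\eta\le1/(2n)$, and let $\partial_e$ denote differentiation with respect to $b$ in the direction $e\in\RR^{d+1}$. Then
\begin{align}
|J(y,b;z)|&\le C\eta\,\omega(z,y),\label{J0}\\
|\partial_eJ(y,b;z)-\Phi(z\cdot y)\Pi_ye|&\le Cn\eta\,\omega(z,y)\,|e|.\label{J1}
\end{align}
\end{lemma}

\begin{proof}
Put $f(u)=u/|u|$ and $u=y+s(b-y)$. The first two derivatives of $f$ are bounded for $|u|\ge1/2$, and $Df(y)=\Pi_y$. Hence $|\gamma-y|\le C\eta$, $|\gamma'|\le C\eta$ and $|\partial_e\gamma|\le C|e|$, while
\[
\partial_e\gamma'=Df(u)e+sD^2f(u)(e,b-y)=\Pi_ye+O(\eta|e|).
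\]
Now (\ref{J0}) follows from (\ref{decay}) and (\ref{omega}). Differentiation of (\ref{J}) gives
\[
\partial_eJ=\int_0^1\Bigl[\bigl(\nabla_\gamma\Phi(z\cdot\gamma)\cdot\partial_e\gamma\bigr)\gamma'+\Phi(z\cdot\gamma)\,\partial_e\gamma'\Bigr]ds .
\]
The first summand is $O(n\eta\,\omega(z,y)|e|)$. In the second, $\Phi(z\cdot\gamma)=\Phi(z\cdot y)+O(n\eta\,\omega(z,y))$. This proves (\ref{J1}).
\end{proof}

\begin{theorem}\label{th:contr}
There are constants $C_0\ge1$ and $\delta_0\in(0,1/2]$, depending only on $d$, with the following property. Let $0<\delta\le\delta_0$, and suppose that $a_1,\dots,a_N$ have a $\rho$-allocation with
\begin{equation}\label{cond}
n\rho\le\delta,\qquad\sum_{i\in I}\sigma_i\le\delta\sigma .
\end{equation}
Then, on the ball $\mathcal B=\{v\in\mathcal V:\|v\|\le4C_0\rho\}$,
\begin{equation}\label{half}
\|T0\|\le C_0\rho,\qquad\|Tv-T\tilde v\|\le\tfrac12\|v-\tilde v\| .
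\end{equation}
The iterates $v^0=0$, $v^{k+1}=Tv^k$ converge to the unique fixed point $v^*\in\mathcal B$. The points $x_i=x_i(v^*)$ form an $(n-1)$-design, and
\begin{equation}\label{rate}
|x_i(v^k)-x_i|\le2^{1-k}C_0\rho,\qquad
|x_i-x_j|\ge\tfrac12|a_i-a_j|\quad(i,j\notin I).
\end{equation}
\end{theorem}

\begin{proof}
By (\ref{J0}) with $\eta=\rho$, and by (\ref{omega}),
\[
|T0(z)|\le C\rho\int_{\Sd}\omega(z,y)\,d\sigma(y)\le C_0\rho .
\]
This fixes $C_0$. For $v\in\mathcal B$ and $y$ in the support of $\sigma_i$ we have $|b_i(v)-y|\le\eta:=(1+4C_0)\rho$. If $\delta_0$ is small, then $\eta\le1/(2n)$.

We estimate the derivative of $T$ at $v\in\mathcal B$ in a direction $e\in\mathcal V$. The field $w(y)=\Pi_ye(y)$ is a polynomial of degree at most $5n+2$, and $\|w\|\le\|e\|$. For $i\notin I$, by (\ref{J1}), the derivative of the bracket in (\ref{T}) equals
\[
\Phi(z\cdot y)\,\Pi_y\bigl(w(y)-w(a_i)\bigr)+O\bigl(n\eta\,\omega(z,y)\|e\|\bigr).
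\]
By (\ref{bern}), $|w(y)-w(a_i)|\le Cn\rho\|e\|$. The whole expression is therefore $O(\delta\,\omega(z,y)\|e\|)$. For $i\in I$ the derivative is $\Phi(z\cdot y)w(y)$. Summing over $i$, and using (\ref{cond}) and (\ref{omega}), we obtain
\[
\|DT(v)e\|\le C\delta\|e\| .
\]
This proves (\ref{half}) when $\delta_0$ is small.

It follows that $T$ is a contraction of $\mathcal B$ into itself, and that $\|v^k-v^*\|\le2^{-k}\|v^*\|\le2^{1-k}C_0\rho$. Theorem \ref{th:fixed} shows that the $x_i$ form a design. We have $|b_i(v)|\ge1$, and radial projection does not increase distances outside the open unit ball. This gives the first bound in (\ref{rate}).

Finally, let $w^*(y)=\Pi_yv^*(y)$. For $i\notin I$ we have $x_i=F(a_i)$, where
\[
F(y)=\frac{y+w^*(y)}{(1+|w^*(y)|^2)^{1/2}} .
\]
By (\ref{bern}), the Lipschitz constant of $F(y)-y$ is at most $Cn\|v^*\|\le C\delta$. This is at most $1/2$ for small $\delta_0$, and the second bound follows.
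\end{proof}

\section{Parameter choice strategies}

It remains to turn Theorem \ref{th:contr} into a finite computation. In the first subsection we choose the initial points and the degree. In the second we choose the parameters of the discretization. Throughout, $h=N^{-1/d}$ and $I=\emptyset$.

\subsection{Choice of the initial points and of the degree}\label{s:init}

We divide $\Sd$ into $N$ cells of equal measure by induction on the dimension. The circle is divided into equal arcs, whose centers are their midpoints.

For $d\ge2$, write $y=(\cos\theta,y'\sin\theta)$ with $y'\in\mathbb S^{d-1}$, and let
\[
m=\max\{0,\lfloor(N/2)^{1/d}\rfloor-1\}.
\]
Around each pole we cut off the caps of measure $j^d/N$, $j=1,\dots,m$. This produces $2m+1$ zones. The $j$th zone from either pole has measure $N_j/N$, where $N_j=j^d-(j-1)^d$ for $j\le m$. The middle zone has index $m+1$, with $N_{m+1}=N-2m^d$. We divide a zone of index $j$ by applying to the variable $y'$ the partition of $\mathbb S^{d-1}$ into $N_j$ cells.

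Each cell $Q_i$ is then a box in polar coordinates, and $\sigma(Q_i)=1/N$. Let $y_i(\xi)$, $\xi\in[-1,1]^d$, be its parametrization in which each polar angle is an affine function of one coordinate of $\xi$. The center of the cell is $a_i=y_i(0)$. We write $d\sigma=g_i(\xi)\,d\xi$ on $Q_i$. Both $y_i$ and $g_i$ are entire functions.

\begin{lemma}\label{le:part}
We have $|a_i-a_j|\ge ch$ for $i\ne j$. For complex $\xi$ with $\max_k|\xi_k|\le3$,
\begin{equation}\label{cell}
|y_i(\xi)-a_i|\le C_1h,\qquad|g_i(\xi)|\le C/N ,
\end{equation}
where $C_1=C_1(d)$. Given a point of $\Sd$ and $R\ge1$, one can find, in time polynomial in $R$ and $\log 2N$, a list of $O(R^d)$ cells that includes all those with center within distance $Rh$ of that point.
\end{lemma}

\begin{proof}
The statements are clear for the circle, and we use induction on $d$. We have $N_j\asymp j^{d-1}$ for $1\le j\le m+1$, and $m+1\asymp1/h$. The measure of a cap of radius $\theta\le\pi/2$ is comparable to $\theta^d$, and its derivative is comparable to $\theta^{d-1}$. Hence a zone of index $j$ has width $\asymp h$, and $\sin\theta\asymp jh$ on its middle parallel. The partition of $\mathbb S^{d-1}$ used in this zone has scale $N_j^{-1/(d-1)}\asymp1/j$.

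Centers in different zones are separated by $ch$ in $\theta$. Centers in the same zone are separated by $c\cdot jh\cdot j^{-1}$. For the stated complex $\xi$, the angle $\theta$ varies by $O(h)$, we have $\sin\theta=O(jh)$, and $y'$ varies by $O(1/j)$. This gives the first bound in (\ref{cell}). Likewise $g_i=O(h\,(jh)^{d-1}/N_j)=O(1/N)$.

To list the cells near a point $z=(\cos\vartheta,z'\sin\vartheta)$, we locate by bisection the $O(R)$ zones that can contain their centers. In a zone of index $j$, a center within $Rh$ of $z$ has its component $y'$ within $CR/j$ of $z'$. The induction hypothesis therefore applies. All comparisons may be made with a tolerance comparable to the current scale, since superfluous cells are allowed.
\end{proof}

The restrictions of $\sigma$ to the cells form a $\rho$-allocation with $\rho=C_1h$. We fix a small rational $\delta\le\delta_0$, depending only on $d$, take $C_1$ to be an integer, and set
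\begin{equation}\label{nchoice}
n=\lfloor\delta/\rho\rfloor .
\end{equation}
If $n\ge2$, let $X_N=(x_1,\dots,x_N)$ be the design given by Theorem \ref{th:contr}. For the finitely many remaining values of $N$, let $x_i=a_i$.

\subsection{Choice of the discretization parameters}

Three more parameters are needed: the order $q$ of a Gauss rule on each cell, a radius $R/n$ at which the kernel is truncated, and the number $k_*$ of iterations. They depend on the required accuracy, whereas $X_N$ does not.

\begin{theorem}\label{th:main}
For every $d\ge2$ there are constants $c,C>0$ and a deterministic algorithm with the following properties.

{\rm(i)} For all integers $t\ge1$ and $N\ge Ct^d$, the configuration $X_N$ is a spherical $t$-design on $\Sd$, and $|x_i-x_j|\ge cN^{-1/d}$ for $i\ne j$.

{\rm(ii)} Given $N$, an index $i$ and an accuracy $\varepsilon=2^{-r}$, $r\in\mathbb N$, the algorithm returns a rational vector within distance $\varepsilon$ of $x_i$. It uses $O(L^C)$ bit operations, where $L=\log(2N/\varepsilon)$.

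In particular, all of $X_N$ is computed to accuracy $\varepsilon$ in $O(NL^C)$ bit operations.
\end{theorem}

\begin{proof}
Part (i) follows from Theorem \ref{th:contr}, Lemma \ref{le:part} and (\ref{nchoice}). For (ii) we may assume that $n\ge2$, so that $n\asymp1/h$. We may also assume that $\varepsilon\le\rho$, since this changes $L$ by at most a constant factor.

\emph{Quadrature.} On each cell, (\ref{T}) consists of an integral over $\xi\in[-1,1]^d$ and an integral over $(\xi,s)\in[-1,1]^d\times[0,1]$. We replace both by tensor Gauss--Legendre rules with $q$ nodes in each variable, and call the resulting map $T_q$.

Let $v\in\mathcal B$, and let $\xi_1,\dots,\xi_d,s$ be complex numbers of modulus at most $3$. By (\ref{cell}), the vector $u=(1-s)y_i(\xi)+sb_i(v)$ is $a_i+O(h)$. Since $h\le\delta$, for small $\delta$ the function $\gamma=u/(\sum_ku_k^2)^{1/2}$ is holomorphic, and both $\gamma-a_i$ and $\gamma'$ are $O(h)$. By (\ref{growth}) and (\ref{cell}), the integrands, including the factor $g_i$, are bounded by $Cn^d/N$ on this polydisc. Taylor expansion in each variable shows that the quadrature error on one cell is at most $Cn^d2^{-q}/N$. Summation gives
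\begin{equation}\label{quad}
\|T_qv-Tv\|\le Cn^d2^{-q},\qquad v\in\mathcal B .
\end{equation}

The function $T_qv$ has the form
\begin{equation}\label{sources}
T_qv(z)=\sum_\nu\Phi(z\cdot\zeta_\nu)\,c_\nu,\qquad\zeta_\nu\in\Sd,\qquad\sum_\nu|c_\nu|\le C .
\end{equation}
Each cell $Q_i$ contributes $O(q^{d+1})$ terms, whose points $\zeta_\nu$ lie within $Ch$ of $a_i$. These terms depend only on the values of $v$ at $a_i$ and at the $q^d$ Gauss nodes of $Q_i$. We call these the \emph{nodal values} of the cell. Changing all nodal values by at most $\eta\le h$ changes (\ref{sources}) by at most $Cn^d\eta$, as one sees by differentiating the integrands as in Lemma \ref{le:J}.

\emph{Truncation.} When (\ref{sources}) is evaluated at a node $z$, we keep only the cells that Lemma \ref{le:part} lists for the radius $R/n$ around $z$. There are $O(R^d)$ of them. By (\ref{decay}), the omitted terms contribute at most $Cn^de^{-c_0\sqrt R}$.

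\emph{Propagation of errors.} The algorithm stores approximate nodal values, starting from zero, and we put $\tilde v^0=0$. Let $\tilde v^{k+1}\in\mathcal V$ be the exact polynomial (\ref{sources}) formed from the values stored at stage $k$. The values stored at stage $k+1$ are computed from it with truncation and rounding.

Suppose that $\tilde v^k\in\mathcal B$ and that the stored values are within $\eta$ of the nodal values of $\tilde v^k$. Then (\ref{quad}) gives
\[
\|\tilde v^{k+1}-T\tilde v^k\|\le Cn^d(2^{-q}+\eta).
\]
We choose
\[
\eta=c\,\varepsilon\,n^{-d},\qquad q=\lceil CL\rceil,\qquad R=\lceil CL^2\rceil,\qquad k_*=\lceil CL\rceil .
\]
With suitable constants, the last error is at most $\varepsilon/8$, and the truncation error is at most $\eta/2$. We allow a further $\eta/2$ for rounding. By (\ref{half}), $\|\tilde v^{k+1}\|\le3C_0\rho+\varepsilon/8\le4C_0\rho$. By induction, all the $\tilde v^k$ lie in $\mathcal B$, and
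\[
\|\tilde v^{k}-v^*\|\le2^{1-k}C_0\rho+\varepsilon/4 .
\]
Inserting the value stored for $a_i$ at stage $k_*$ into (\ref{points}) therefore gives $x_i$ to within $\varepsilon$.

\emph{Cost.} A value stored at stage $k+1$ depends only on values stored at stage $k$ within distance $CR/n$. To obtain $x_i$, it thus suffices to compute at stage $k$ the values within distance $C(k_*-k+1)R/n$ of $a_i$. This involves $O((k_*R)^d)$ cells. The total number of kernel evaluations is
\[
O\bigl(k_*\cdot(k_*R)^dq^d\cdot R^dq^{d+1}\bigr),
\]
which is polynomial in $L$.

Each evaluation takes place at an angle $\theta\le CR/n$. It requires $O(L)$ values $\kappa_m(\cos\theta)$ with $m\le3n$, followed by repeated squaring as in (\ref{Phi}). Since $(m-l)(m+d+l)\le m(m+d)$ for $l\ge0$, the $k$th term of the series (\ref{hyp}) has modulus at most $(CR)^{2k}/(k!)^2$. Hence $O(R+L)$ terms suffice, and no term exceeds $e^{CR}$. A working precision of $O(L^2)$ bits is therefore enough to keep the rounding error below $\eta/2$.

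The Gauss rules, the elementary functions and the boundaries of the zones can all be computed to this precision in time polynomial in $L$. For the boundaries we use bisection, noting that the measure of a cap is an elementary function of its radius, with derivative at least $c/N$ at each boundary. This completes the proof.
\end{proof}

\textbf{Remark 5.1.} By \cite{BH}, the rules $X_N$ have worst-case integration error $O(N^{-s/d})$, the optimal order, in every Sobolev space $H^s(\Sd)$ with $s>d/2$. They also supply the equal-weight nodes required in \cite{ACSW}, with $O(M^d)$ points for approximation of degree $M$.

\section{Examples}

In this section we apply the construction to two further questions about designs.

Our first example concerns nested designs. Zheng and Zhuang \cite{ZZ} showed that a design of optimal size can be extended to a $t$-design with $O(t^{2d+1})$ points, and raised the question of the optimal order. We show that this order is $t^d$. Here, as in (\ref{design}), repeated points are allowed.

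\begin{theorem}\label{th:nested}
Let $1\le s\le t$ and $K\ge1$. Every $s$-design with $N_0\le Ks^d$ points is contained in a $t$-design with $N$ points, for every $N\ge CKt^d$.
\end{theorem}

\begin{proof}
Let $a_1,\dots,a_{N_0}$ be the given design, and put $I=\{1,\dots,N_0\}$, $n=t+1$ and $\rho=\delta_0/n$.

With $m=\lfloor s/2\rfloor$, exactness gives
\[
\sum_{i\in I}\kappa_m(y\cdot a_i)^2=N_0/D_m\le CK,\qquad y\in\Sd .
\]
By (\ref{kappa}), $\kappa_m(y\cdot a)\ge1/2$ whenever $|y-a|\le1/s$. So at most $CK$ of the given points lie within distance $\rho$ of any $y$. For $i\in I$, let $\sigma_i$ be the uniform measure of mass $1/N$ on the cap $|y-a_i|\le\rho$. Then
\[
\sum_{i\in I}\sigma_i\le\frac{CK}{N\rho^d}\,\sigma\le\delta_0\sigma ,
\]
provided that the constant in the theorem is large enough.

The remaining measure $\sigma'=\sigma-\sum_{i\in I}\sigma_i$ is at least $\sigma/2$. It therefore gives mass at least $1/N$ to each cell of the partition of Section \ref{s:init} with $\lfloor N/2\rfloor$ cells. The graph of touching cells is connected, so its cube has a Hamiltonian cycle \cite{Ka}. We order the cells along this cycle and divide $\sigma'$, in that order, into $N-N_0$ portions $\sigma_i$ of mass $1/N$.

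Each portion is taken from at most two consecutive cells. Its support thus has diameter at most $CN^{-1/d}\le\rho$. Choosing $a_i$ in that support, we obtain a $\rho$-allocation that satisfies (\ref{cond}) with $\delta=\delta_0$. Theorem \ref{th:contr} now applies.
\end{proof}

Our second example concerns curves. A closed curve $\Gamma\subset\Sd$ is a \emph{$t$-design curve} if the arc-length average of every $p\in\PP_t$ over $\Gamma$ equals $\int p\,d\sigma$. Ehler and Gr\"ochenig \cite{EG} proved that its length is at least $ct^{d-1}$, attained this order for $d=2$, and asked whether it is attained in higher dimensions. Lindblad \cite{Li} settled the case $d=3$; see \cite{KiM} for recent work on short design curves. The discrete operator (\ref{ls}) gives an answer in all dimensions.

\begin{theorem}\label{th:curves}
For $d\ge3$, $t\ge1$ and every $\Lambda\ge Ct^{d-1}$, there is a smooth simple closed $t$-design curve on $\Sd$ of length $\Lambda$.
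\end{theorem}

\begin{proof}
We use the kernel $\Phi$ with $n=t$. Let $x_1,\dots,x_N$ be a $6t$-design from Theorem \ref{th:main}, with $N\asymp t^d$, and let $h=N^{-1/d}$. Each $x_i$ is within $Ch$ of the cell $Q_i$. So, as in the preceding proof, the points can be ordered cyclically with consecutive distances at most $Ch$.

Since $d\ge3$, general position gives a smooth simple closed curve $\Gamma_0$ through these points, which is geodesic near each of them and whose arcs between consecutive points have length at most $Ch$. Let $\nu$ be its arc-length measure. For a signed measure $\mu$, write $V\mu(z)=\int\Phi(z\cdot y)\,d\mu(y)$. By (\ref{decay}) and (\ref{omega}),
\[
|V\nu(z)|\le Ch\sum_i\omega(z,x_i)\le ChN\le\Lambda/4 ,
\]
if the constant in the theorem is large. Moreover, (\ref{repro}) and exactness of degree $6t$ give
\begin{equation}\label{disc}
\frac1N\sum_{i=1}^NV\mu(x_i)\,p(x_i)=\int p\,d\mu,\qquad p\in\PP_t .
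\end{equation}

Take $\eta>0$ so small that the geodesic balls of radius $2\eta$ around the $x_i$ are disjoint and meet $\Gamma_0$ only in geodesic segments through their centers. Fix a smooth function $0\le\chi\le1$, supported in $(-1,1)$, with $\chi(0)=1$. In normal coordinates at $x_i$, we replace the segment $(s,0,\dots,0)$, $|s|\le\eta$, by
\[
\bigl(s,\ u_i\,\chi(s/\eta)\sin\lambda s,\ 0,\dots,0\bigr),\qquad0\le u_i\le\eta .
\]
The resulting curve $\Gamma_u$ is smooth and simple.

The increase $\ell(u_i)$ in length is continuous and nonnegative, and $\ell(0)=0$. For large $\lambda$ we have $\ell(\eta)>2\Lambda/N$. Let $\bar u$ be the first value at which $\ell(\bar u)=2\Lambda/N$. For $u\in[0,\bar u]^N$, the arc-length measure of $\Gamma_u$ is
\[
\nu+\sum_i\ell(u_i)\delta_{x_i}+\mu_u .
\]
Here $\mu_u$ is supported in the balls, has zero mass on each of them, and has total variation at most $C(\Lambda+N\eta)$. By (\ref{decay}),
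\[
\|V\mu_u\|\le Cn^{d+1}\eta(\Lambda+N\eta).
\]
This bound does not involve $\lambda$, so we may assume that $\eta$ was chosen to make it at most $\Lambda/4$.

The continuous functions
\[
F_i(u)=\ell(u_i)-\frac1N\bigl(\Lambda-V(\nu+\mu_u)(x_i)\bigr)
\]
are then negative when $u_i=0$ and positive when $u_i=\bar u$. By the Poincar\'e--Miranda theorem they have a common zero $u$. For this $u$, (\ref{design}) and (\ref{disc}) give
\[
\sum_i\ell(u_i)p(x_i)=\Lambda\int_{\Sd}p\,d\sigma-\int p\,d(\nu+\mu_u),\qquad p\in\PP_t .
\]
Thus the integral of $p$ over $\Gamma_u$ is $\Lambda\int p\,d\sigma$. Taking $p=1$ shows that $\Gamma_u$ has length $\Lambda$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACSW} C. An, X. Chen, I. H. Sloan, and R. S. Womersley, \emph{Regularized least squares approximations on the sphere using spherical designs}, SIAM J. Numer. Anal., 50 (2012), pp.~1513--1534.

\bibitem{AZ} C. An and X. Zhuang, \emph{A survey on spherical designs: existence, numerical constructions and applications}, arXiv:2601.11963, 2026.

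\bibitem{BRV1} A. Bondarenko, D. Radchenko, and M. Viazovska, \emph{Optimal asymptotic bounds for spherical designs}, Ann. of Math., 178 (2013), pp.~443--452.

\bibitem{BRV2} A. Bondarenko, D. Radchenko, and M. Viazovska, \emph{Well-separated spherical designs}, Constr. Approx., 41 (2015), pp.~93--112.

\bibitem{BH} J. S. Brauchart and K. Hesse, \emph{Numerical integration over spheres of arbitrary dimension}, Constr. Approx., 25 (2007), pp.~41--71.

\bibitem{CFL} X. Chen, A. Frommer, and B. Lang, \emph{Computational existence proofs for spherical $t$-designs}, Numer. Math., 117 (2011), pp.~289--305.

\bibitem{DGS} P. Delsarte, J. M. Goethals, and J. J. Seidel, \emph{Spherical codes and designs}, Geom. Dedicata, 6 (1977), pp.~363--388.

\bibitem{EG} M. Ehler and K. Gr\"ochenig, \emph{$t$-design curves and mobile sampling on the sphere}, Forum Math. Sigma, 11 (2023), e105.

\bibitem{GP} M. Gr\"af and D. Potts, \emph{On the computation of spherical designs by a new optimization approach based on fast spherical Fourier transforms}, Numer. Math., 119 (2011), pp.~699--724.

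\bibitem{HS} R. H. Hardin and N. J. A. Sloane, \emph{McLaren's improved snub cube and other new spherical designs in three dimensions}, Discrete Comput. Geom., 15 (1996), pp.~429--441.

\bibitem{IT} K. G. Ivanov and V. Totik, \emph{Fast decreasing polynomials}, Constr. Approx., 6 (1990), pp.~1--20.

\bibitem{Ka} J. J. Karaganis, \emph{On the cube of a graph}, Canad. Math. Bull., 11 (1968), pp.~295--296.

\bibitem{KiM} E. J. King and D. G. Mixon, \emph{Short spherical $t$-design curves}, arXiv:2607.15386, 2026.

\bibitem{KM} J. Korevaar and J. L. H. Meyers, \emph{Spherical Faraday cage for the case of equal point charges and Chebyshev-type quadrature on the sphere}, Integral Transform. Spec. Funct., 1 (1993), pp.~105--117.

\bibitem{L} P. Leopardi, \emph{A partition of the unit sphere into regions of equal area and small diameter}, Electron. Trans. Numer. Anal., 25 (2006), pp.~309--327.

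\bibitem{Li} A. Lindblad, \emph{Asymptotically optimal $t$-design curves on $S^3$}, preprint, 2024.

\bibitem{PST} S. V. Pereverzyev, I. H. Sloan, and P. Tkachenko, \emph{Parameter choice strategies for least-squares approximation of noisy smooth functions on the sphere}, arXiv:1501.02090, 2015.

\bibitem{Sch} I. J. Schoenberg, \emph{Positive definite functions on spheres}, Duke Math. J., 9 (1942), pp.~96--108.

\bibitem{Sz} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., American Mathematical Society, Providence, RI, 1975.

\bibitem{W} R. S. Womersley, \emph{Efficient spherical designs with good geometric properties}, arXiv:1709.01624, 2017.

\bibitem{X} Z. Xiang, \emph{Explicit spherical designs}, Algebr. Comb., 5 (2022), pp.~347--369.

\bibitem{ZZ} R. Zheng and X. Zhuang, \emph{On the existence and estimates of nested spherical designs}, preprint, 2024.

\end{thebibliography}

\end{document}
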